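\documentclass[12pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\wC}{\widehat{\C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Rs}{\mathbf{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Spectral gaps for frame flows in infinite volume]
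{Spectral gaps for frame flows on convex cocompact hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the frame flow of a convex cocompact hyperbolic $3$-manifold of infinite volume has an essential spectral gap beyond the critical line $\re s=1$, uniformly over its Fourier modes. This happens if and only if the manifold contains no closed totally geodesic surface. In that case we prove a polynomial resolvent bound, which is also uniform over unitary twists, and a finite resonance expansion of correlations whose error decays faster than the tempered rate $e^{-t}$. In the opposite case, $s=1$ is a resonance of infinitely many modes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a torsion-free, non-elementary, convex cocompact subgroup of $G=\mathrm{PSL}_2(\C)$ such that $M=\Gamma\backslash\Hh^3$ is not compact. Its limit set $\Lambda$ is a proper closed subset of the Riemann sphere $\wC$, and its critical exponent satisfies $\delta<2$ \cite{Sul84}. The bundle of oriented orthonormal frames is $FM=\Gamma\backslash G$. The \emph{frame flow} $(\Phi_t)$ transports a frame in parallel along the geodesic tangent to its first vector. We write $X$ for its generator.

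The flow commutes with the rotation of the last two vectors. Functions on $FM$ therefore split into Fourier modes, indexed by an integer $\ell$ that we call the \emph{spin}. We also allow a twist by a finite-dimensional unitary representation $\rho$ of $\Gamma$. On each mode, the resolvent
\begin{equation}\label{eq:resolvent}
\Rs_{\ell,\rho}(s)f=(X+s-2)^{-1}f=\int_0^\infty e^{-(s-2)t}f\circ\Phi_{-t}\,dt,\qquad \re s>2,
\end{equation}
continues meromorphically to $\C$ as an operator $C_c^\infty\to\mathcal D'$ \cite{DG16}. Its poles are the \emph{resonances of spin $\ell$}. In this normalization the leading resonance is $s=\delta$. The tempered representations of $G$ correspond to the \emph{critical line} $\re s=1$, that is, to correlations of size $e^{-t}$.

\begin{definition}
The frame flow has a \emph{uniform essential gap} if, for some $\beta>0$, there are only finitely many pairs $(s,\ell)$ such that $\re s>1-\beta$ and $s$ is a resonance of spin $\ell$ with $\rho$ trivial.
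\end{definition}

If $\delta<1$, the property follows from the convergence of \eqref{eq:resolvent}. If $\delta\geq1$, it is the frame flow version of the essential gap problem for hyperbolic trapping \cite[Conjecture 3]{Zwo17}. We show that it has exactly one obstruction.

\textbf{Statement of the main result.} The frequency and the spin are combined in one complex number,
\[
\zeta=\im s-i\ell .
\]
Totally geodesic surfaces are allowed to be immersed.

\begin{theorem}\label{thm:main}
\textup{(i)} Assume that $M$ contains no closed totally geodesic surface. There are $\beta,R>0$ and $m\in\mathbb N$, depending only on $M$, such that no $\Rs_{\ell,\rho}$ has a pole in the region
\begin{equation}\label{eq:region}
\re s\geq1-\beta,\qquad |\zeta|\geq R .
\end{equation}
For each compact set $\U\subset FM$ there is $C>0$, independent of $s$, $\ell$ and $\rho$, such that in this region
\begin{equation}\label{eq:mainbound}
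\bigl|\langle \Rs_{\ell,\rho}(s)f_1,f_2\rangle\bigr|\leq C|\zeta|^2\,\|f_1\|_{C^1}\|f_2\|_{C^m}
\end{equation}
for all smooth $f_1,f_2$ of spin $\ell$ supported in $\U$.

\textup{(ii)} Assume that $M$ contains a closed totally geodesic surface. Then $s=1$ is a resonance of spin $\ell$, with $\rho$ trivial, for all even $\ell$ with $|\ell|$ large enough.

In particular, the frame flow has a uniform essential gap if and only if $M$ contains no closed totally geodesic surface.
\end{theorem}

A closed totally geodesic surface produces a round circle in $\Lambda$. So (i) applies to every Schottky group, and to every quasi-Fuchsian closed surface group whose limit set is not a circle. The latter groups all have $\delta>1$. Taking induced representations for $\rho$ shows that the same $\beta$ and $R$ work for all finite covers of $M$.

\begin{corollary}\label{cor:expansion}
Assume that $M$ contains no closed totally geodesic surface. There are $\beta'>0$ and finitely many $s_1,\dots,s_J\in\C$ with the following property. For all $f_1,f_2\in C_c^\infty(FM)$ there are polynomials $P_1,\dots,P_J$ such that
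\[
\int_{FM}(f_1\circ\Phi_{-t})\,\overline{f_2}\,dg=\sum_{j=1}^J P_j(t)e^{(s_j-2)t}+O\bigl(e^{-(1+\beta')t}\bigr),\qquad t\to+\infty,
\]
where $dg$ is the Haar measure.
\end{corollary}

\begin{remark}
The constant $\beta$ comes from a compactness argument, and we have no lower bound for it.
\end{remark}

\textbf{Existing results.} Sarkar and Winter \cite{SW21} proved exponential mixing of frame flows on Zariski dense convex cocompact manifolds. Their estimates are uniform in the spin, but they concern a thin strip to the left of $\re s=\delta$. For $\delta>1$, Mohammadi and Oh \cite{MO15} obtained exponential mixing from representation theory. That method bounds the tempered part of $L^2(\Gamma\backslash G)$ as a whole and does not cross the critical line.

Gaps beyond the critical line are known for scalar problems. Dyatlov and Zahl \cite{DZa16} reduced them to a fractal uncertainty principle, and Dyatlov and Zworski \cite{DZ20} gave a version of the reduction which works directly on the boundary. Bourgain and Dyatlov \cite{BD18} proved this principle in dimension one, and with it the gap for all convex cocompact surfaces. Cohen \cite{Coh25} extended the principle to sets that are porous along lines. We therefore do not claim the resonance-free strip for $\ell=0$ as new. The content of Theorem \ref{thm:main} is the uniformity in $\ell$, including the regime $|\im s|\ll|\ell|$, together with the exact obstruction. The link between lines in porous sets and totally geodesic submanifolds, through Ratner's theorems, appears in the work of Kim and Miller \cite{KM25} on eigenfunctions.

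For closed hyperbolic $3$-manifolds, Guillarmou and K\"uster \cite{GK21} proved a gap which is uniform in the spin and extends up to the critical line. Namazi \cite{Nam26} studies closed manifolds of any dimension. Like these papers, we use the frequency and the spin together as a semiclassical parameter, and we argue by contradiction with a semiclassical measure as in \cite{Dya16}. In the closed case resonances accumulate along the critical line, so the line cannot be crossed.

\textbf{The strategy.} Part (i) is proved in four steps.
\begin{itemize}
\item Horocyclic derivatives shift $s$ by one, into the region where \eqref{eq:resolvent} converges. As in \cite{DFG15,GHW18}, this reduces the problem to distributions on $\C$ which are almost supported in $\Lambda$ and almost $\Gamma$-equivariant.
\item If the estimate fails, these distributions have a semiclassical measure with parameter $h=1/|\zeta|$. Phase space is identified with pairs of boundary points. Equivariance forces both points to lie in $\Lambda$.
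\item We magnify by the factor $1/h$ at a well chosen point. The limit is a nonzero tempered distribution. Its support and the support of its Fourier transform both lie in M\"obius images of $\Lambda$.
\item A qualitative uncertainty principle, Lemma \ref{lem:uncertainty}, then produces a round circle in $\Lambda$. Ratner's theorem turns this circle into a closed surface.
\end{itemize}
For part (ii) we construct resonant states by summing explicit densities over the $\Gamma$-orbit of a circle.

\textbf{Perspectives.} Two questions remain open here. First, in case (ii), we expect that the resonances at $s=1$ are the only ones that prevent a uniform gap, but we do not prove this. Second, our identification of phase space uses that multiplication by $\zeta\neq0$ is invertible on $\C$. In higher dimensions the corresponding linear map can be degenerate when the highest weight is singular, and the proof does not apply as it stands.

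\section{Analytic preliminaries}

\subsection{Semiclassical measures}\label{ssec:measures}
We pair a point $x\in\C$ with a frequency $\xi\in\C$ by $\re(\xi x)$. For $0<h\leq1$ and $k\in\Z$, put
\[
\|w\|_k=\|(1-h^2\Delta)^{k/2}w\|_{L^2(\C)} .
\]
Distributions take values in a finite-dimensional Hermitian space. Scalar operators have the same norm on vector-valued functions, so no constant below depends on the dimension of that space.

Let $h_j\to0$. Let $w_j$ be supported in a fixed disc, with $\|w_j\|_{-m}\leq1$ for $h=h_j$. After extraction, there is a positive Radon measure $\mu$ on $\C\times\C$ such that
\[
\langle\Op_{h_j}(b)w_j,w_j\rangle\to\int b\,d\mu,\qquad b\in C_c^\infty(\C\times\C).
\]
We use three standard consequences of the symbolic calculus, for which we refer to \cite[Appendix E]{DZ19}.
\begin{enumerate}
\item[(a)] If $f,b\in C_c^\infty(\C)$ and $\supp f\times\supp b$ does not meet $\supp\mu$, then $f\,b(h_jD)w_j\to0$ in $L^2$.
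\item[(b)] If $w_j\to0$ in $L^2_{\mathrm{loc}}(O)$ for an open set $O$, then $\mu(O\times\C)=0$.
\item[(c)] Let $\gamma$ be holomorphic and injective on $O$. Suppose that
\[
w_j\circ\gamma-a_je^{i\re F_j/h_j}\rho_jw_j\to0\quad\text{in }L^2(O).
\]
Here the $\rho_j$ are constant unitary matrices, the $F_j$ are holomorphic, and $a_j\to a$, $F_j\to F$ in $C^\infty(O)$. Then, for Borel sets $E\subset O\times\C$,
\[
\mu(\widetilde\gamma E)=\int_E|a\gamma'|^2\,d\mu,\qquad
\widetilde\gamma(x,\xi)=\Bigl(\gamma x,\frac{\xi+F'(x)}{\gamma'(x)}\Bigr).
\]
\end{enumerate}

\subsection{An uncertainty principle}
The next lemma is a two-dimensional relative of Beurling's gap theorem. Its proof is the argument behind Kashiwara's watermelon theorem, in the form given by Sj\"ostrand \cite{Sjo82}, applied along a single sequence of frequencies.

\begin{lemma}\label{lem:uncertainty}
Let $W\in\mathcal S'(\R^2)$ be nonzero, with $\supp W\neq\R^2$. There is a unit vector $\nu$ such that
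\[
\dist(\lambda\nu,\supp\widehat W)=o(|\lambda|),\qquad\lambda\to\pm\infty .
\]
\end{lemma}

\begin{proof}
Choose a point outside $\supp W$ and a nearest point of $\supp W$. After a translation and a rotation, these are $re_1$ and $0$, with $r>0$. Thus
\begin{equation}\label{eq:hole}
0\in\supp W,\qquad \dist(ae_1,\supp W)=a\quad\text{for }0\leq a\leq r .
\end{equation}
We claim that $\nu=e_1$ works. Otherwise there are $c>0$, $\kappa\in\{\pm1\}$ and $\lambda_n\to+\infty$ such that $\dist(-\kappa\lambda_ne_1,\supp\widehat W)\geq c\lambda_n$.

For $u=a+ib\in\C^2$, with $a,b\in\R^2$, define the entire function
\[
F_n(u)=\bigl\langle W(z),e^{-\lambda_n(z-u)\cdot(z-u)/2}\bigr\rangle
=\frac1{2\pi\lambda_n}\bigl\langle\widehat W(\xi),e^{iu\cdot\xi-|\xi|^2/(2\lambda_n)}\bigr\rangle ,
\]
and the plurisubharmonic function $\psi_n=\lambda_n^{-1}\log|F_n|$. The moduli of the two test functions are
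\[
e^{\lambda_n(|b|^2-|z-a|^2)/2}\qquad\text{and}\qquad e^{\lambda_n|b|^2/2-|\xi+\lambda_nb|^2/(2\lambda_n)} .
\]
Their derivatives cost only polynomial factors. We may cut them off to small uniform neighbourhoods of $\supp W$ and $\supp\widehat W$. This gives, locally uniformly in $u$,
\begin{align}
\limsup\psi_n(u)&\leq\tfrac12|b|^2-\tfrac12\dist(a,\supp W)^2,\label{eq:psh1}\\
\limsup\psi_n(u)&\leq\tfrac12|b|^2-\tfrac1{10}c^2\qquad\text{if }|b-\kappa e_1|<c/2 .\label{eq:psh2}
\end{align}
By \cite[Theorem 4.1.9]{Hor}, a subsequence either tends to $-\infty$ locally uniformly, or converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $\psi$. In the second case $\psi$ satisfies the bounds \eqref{eq:psh1} and \eqref{eq:psh2} at every point where they apply. We show that $\psi(0)<0$.

For $\tau\in\C$ put $\Psi(\tau)=\psi(\tau,0)+\frac12\re(\tau^2)$. We may assume $\Psi\not\equiv-\infty$, so that $\Psi$ is subharmonic. By \eqref{eq:hole} and \eqref{eq:psh1},
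\[
\Psi(\tau)\leq\tfrac12(\re\tau)^2\ \text{ on }\C,\qquad \Psi(\tau)\leq0\ \text{ if }0\leq\re\tau\leq r .
\]
By \eqref{eq:psh2}, $\Psi<0$ near $i\kappa$. The maximum principle gives $\Psi<0$ on the strip $0<\re\tau<r$. Comparison with a harmonic function then gives $c_1>0$ such that
\[
\Psi(\tau)\leq-c_1\log\frac{r/2}{|\tau-r/2|}\qquad\text{for }r/4\leq|\tau-r/2|\leq r/2 .
\]
Hence, on a small circle $|\tau|=\varrho$, we have $\Psi\leq-c_2\varrho$ where $|\arg\tau|\leq\pi/4$, and $\Psi\leq\varrho^2/2$ elsewhere. The sub-mean inequality yields $\psi(0)=\Psi(0)<0$.

By upper semicontinuity and the Hartogs lemma (also contained in \cite[Theorem 4.1.9]{Hor}), in both cases there is $c_3>0$ such that $|F_n|\leq e^{-c_3\lambda_n}$ on a fixed neighbourhood of $0$, along the subsequence. But $\frac{\lambda_n}{2\pi}F_n|_{\R^2}\to W$ as distributions. So $W$ vanishes near $0$, contrary to \eqref{eq:hole}.
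\end{proof}

\section{The frame bundle of a convex cocompact manifold}

\subsection{Coordinates and horocyclic operators}
We use the upper half-space model $\Hh^3=\C\times(0,\infty)$, with base point $o=(0,1)$. After conjugating $\Gamma$, we assume that $\infty\notin\Lambda$. Every $\gamma\in\Gamma$ is then holomorphic near $\Lambda$. Consider the M\"obius maps
\[
t_x(z)=z+x,\qquad a_\eta(z)=\eta z,\qquad n_c(z)=\frac z{cz+1}.
\]
They satisfy $a_\eta^{-1}n_ca_\eta=n_{c\eta}$. The frame flow is $g\mapsto ga_{e^t}$, and $g(0)$ is the backward endpoint of the orbit of $g$. On the open set where $g(0)\neq\infty$ we use the coordinates
\begin{equation}\label{eq:coordinates}
g=t_xa_\eta n_c,\qquad x=g(0)\in\C,\quad\eta=g'(0)\in\C^*,\quad c\in\C .
\end{equation}
A function or distribution $u$ on $G$ has \emph{spin $\ell$ and twist $\rho$} if
\[
u(\gamma ga_{e^{i\theta}})=e^{-i\ell\theta}\rho(\gamma)u(g),\qquad\gamma\in\Gamma,\ \theta\in\R .
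\]
Such objects are sections of a Hermitian bundle over the unit tangent bundle of $M$.

We use the following results of Dyatlov and Guillarmou \cite[Theorems 1 and 2]{DG16}, applied over large neighbourhoods of the convex core. The resolvent \eqref{eq:resolvent} is meromorphic on $\C$. A point $s$ is a pole if there is a nonzero distribution $u$, of spin $\ell$ and twist $\rho$, such that
\begin{equation}\label{eq:state}
(X+s-2)u=0,\qquad\supp u\subset\{g(0)\in\Lambda\},\qquad\mathrm{WF}(u)\subset E_u^* .
\end{equation}
Here $E_u^*$ is the conormal bundle of the weak unstable foliation, which is spanned by the differentials of functions of $g(0)$.

The \emph{horocyclic operators} are
\[
Uf(g)=\partial_cf(gn_c)|_{c=0},\qquad\overline Uf(g)=\partial_{\bar c}f(gn_c)|_{c=0}.
\]
They change the spin by $+1$ and $-1$ respectively. We have $U(f\circ\Phi_{-t})=e^{-t}(Uf)\circ\Phi_{-t}$, and likewise for $\overline U$. By analytic continuation,
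\begin{equation}\label{eq:commutation}
U\Rs_{\ell,\rho}(s)=\Rs_{\ell+1,\rho}(s+1)U,\qquad
\overline U\Rs_{\ell,\rho}(s)=\Rs_{\ell-1,\rho}(s+1)\overline U .
\end{equation}

\begin{lemma}\label{lem:convergence}
Let $K\subset G$ and $\U\subset FM$ be compact, and let $\sigma_0>1+\delta/2$. If $f$ is smooth and supported in $\U$, and $\re s\geq\sigma_0$, then
\[
\|\Rs_{\ell,\rho}(s)f\|_{L^2(K)}\leq C\|f\|_{C^0},
\]
with $C$ independent of $s$, $\ell$ and $\rho$.
\end{lemma}

\begin{proof}
Let $\widetilde\U\subset G$ be a compact lift of $\U$. Suppose that $g\in K$ and $ga_{e^{-t}}\in\gamma\widetilde\U$. Then $d(o,\gamma o)=t+O(1)$, and $g(0)$ lies in a spherical disc of radius $O(e^{-t})$ determined by $\gamma$. For any $\varepsilon>0$ there are $O(e^{(\delta+\varepsilon)t})$ such $\gamma$. Therefore
\[
\|f\circ\Phi_{-t}\|_{L^2(K)}\leq C_\varepsilon e^{(\delta-2+\varepsilon)t/2}\|f\|_{C^0},
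\]
and \eqref{eq:resolvent} converges in $L^2(K)$.
\end{proof}

\subsection{The limit set at small scales}
For $x\in\Lambda$ and small $r>0$, the point $(x,r)\in\Hh^3$ is at bounded distance from the convex hull of $\Lambda$. Since $\Gamma$ acts cocompactly on this hull, there are a compact set $K_0\subset G$ and $r_0>0$ with the following property:
\begin{equation}\label{eq:elevator}
\text{for }x\in\Lambda\text{ and }0<r\leq r_0,\text{ some }\gamma\in\Gamma\text{ satisfies }\gamma\,t_xa_r\in K_0 .
\end{equation}

\begin{lemma}\label{lem:tangent}
Let $x_j\in\C$ and $r_j\to0$. After extraction, the sets $(\Lambda-x_j)/r_j$ converge locally in the Hausdorff sense, either to $\emptyset$ or to $k\Lambda\cap\C$ for some $k\in G$.
\end{lemma}

\begin{proof}
If $\dist(x_j,\Lambda)/r_j$ is unbounded, we can extract a subsequence with empty limit. Otherwise we may take $x_j\in\Lambda$, at the cost of a bounded translation of the rescaled sets. By \eqref{eq:elevator}, $(\Lambda-x_j)/r_j=k_j^{-1}\Lambda$ with $k_j\in K_0$. Extract a convergent subsequence of $(k_j)$.
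\end{proof}

Let $\mathcal P=\{(x,y)\in\Lambda\times\wC:x\neq y\}$, with the diagonal action of $\Gamma$.

\begin{lemma}\label{lem:expansion}
There is a compact set $\mathcal K\subset\mathcal P$ with the following property. For each $(x,y)\in\mathcal P$ there is a sequence $\gamma_n\in\Gamma$ such that $(\gamma_nx,\gamma_ny)\in\mathcal K$ and $|\gamma_n'(x)|\to\infty$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:elevator} with $r=1/n$, and write $k_n=\gamma_nt_xa_{1/n}\in K_0$. Then $\gamma_nx=k_n(0)$ and $\gamma_ny=k_n(n(y-x))$. Since $n(y-x)\to\infty$, the spherical distance between these two points is eventually bounded below in terms of $K_0$ alone. Moreover $|\gamma_n'(x)|=n|k_n'(0)|\to\infty$.
\end{proof}

The next fact is known; see \cite{MMO17} for a study of circles in limit sets. We include the short argument.

\begin{lemma}\label{lem:ratner}
If $\Lambda$ contains a round circle, then $M$ contains a closed totally geodesic surface.
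\end{lemma}

\begin{proof}
The set $\{\Gamma g:g(\R\cup\{\infty\})\subset\Lambda\}$ is nonempty and closed, and it lies over the convex core. So it is compact. It is invariant under the unipotent group $\{t_x:x\in\R\}$, and hence carries an ergodic invariant probability measure.

By Ratner's theorem \cite{Rat91}, which holds for every discrete subgroup, this is the invariant measure on a closed orbit $\Gamma gL$. Here $L$ is a closed connected subgroup containing the unipotent group, and $g^{-1}\Gamma g\cap L$ is a lattice in $L$. In particular $L$ is unimodular. So $L$ is $G$, a conjugate of $\mathrm{PSL}_2(\R)$, or a noncompact group of Euclidean motions of $\C$.

The first case is excluded because $M$ has infinite volume. The third is excluded because all nontrivial elements of $\Gamma$ are loxodromic. In the second case the lattice has no parabolic element, so it is cocompact and gives the surface.
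\end{proof}

\section{Reduction to the boundary}

Given $s$ and $\ell$, write $\sigma=\re s$ and
\begin{equation}\label{eq:character}
\chi(\eta)=|\eta|^{s-2}\Bigl(\frac\eta{|\eta|}\Bigr)^{\ell}=|\eta|^{\sigma-2}e^{i\re(\zeta\log\eta)},\qquad\eta\in\C^* .
\end{equation}
By Lemma \ref{lem:expansion} and compactness, there are $\gamma_1,\dots,\gamma_p\in\Gamma$ such that the open sets $\{|\gamma_i'|>2\}$ cover $\Lambda$. Fix a finite symmetric generating set $S$ of $\Gamma$ containing them. Fix a bounded open neighbourhood $O$ of $\Lambda$ whose closure contains no pole of an element of $S$. Finally, fix an open disc $D$ containing the closures of $O$ and of all $\gamma O$, $\gamma\in S$.

For a distribution $w$ with compact support in $D$, put
\begin{equation}\label{eq:defect}
\A(w)=\operatorname*{ess\,sup}_{x\notin\Lambda}\ \dist(x,\Lambda)^2|w(x)|
+\sum_{\gamma\in S}\bigl\|w\circ\gamma-\chi(\gamma')\rho(\gamma)w\bigr\|_{L^2(O)} .
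\end{equation}
We set $\A(w)=\infty$ if one of the distributions appearing here is not a function. Thus $\A(w)=0$ means that $w$ is equivariant and supported in $\Lambda$.

\textbf{The technical result leading to Theorem \ref{thm:main}.} From now on, the norms $\|\cdot\|_k$ are taken with $h=1/|\zeta|$.

\begin{theorem}\label{thm:technical}
Assume that $\Lambda$ contains no round circle. There are $\beta,C>0$, $R\geq1$ and an even integer $m>0$ such that
\[
\|w\|_{-m}\leq Ch^{-2}\A(w)
\]
whenever $1-\beta\leq\sigma\leq2$ and $|\zeta|\geq R$, for every $\rho$ and every $w$ compactly supported in $D$.
\end{theorem}

We prove this in Section \ref{sec:proof}. We first derive its consequences.

\begin{lemma}\label{lem:implies}
Theorem \ref{thm:technical} implies Theorem \ref{thm:main}\textup{(i)}.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ratner}, $\Lambda$ contains no circle. Decrease $\beta$ so that $1-\beta>\delta/2$. For $\sigma\geq2$ the result follows from Lemma \ref{lem:convergence}. So let $s$ lie in \eqref{eq:region} with $\sigma\leq2$, and assume for now that $s$ is not a pole.

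Put $u=\Rs_{\ell,\rho}(s)f_1$ and $A=\|f_1\|_{C^1}$. The constants below may depend on $\U$ and on the compact sets over which norms are taken. They do not depend on $s$, $\ell$, $\rho$ or $f_1$.

\emph{The boundary distribution.} By \eqref{eq:commutation} and Lemma \ref{lem:convergence}, $Uu$ and $\overline Uu$ are $O(A)$ in $L^2_{\mathrm{loc}}$. In the coordinates \eqref{eq:coordinates}, write $\eta=e^{\tau+i\theta}$ and $\widetilde u=\chi(\eta)u$. Right multiplication by $a_z$ is the map $(x,\eta,c)\mapsto(x,\eta z,cz)$. The equation $(X+s-2)u=f_1$ and the spin condition therefore give
\begin{align*}
\partial_c\widetilde u&=\chi\,Uu, &
\partial_\tau\widetilde u&=\chi\,(f_1-cUu-\bar c\,\overline Uu),\\
\partial_{\bar c}\widetilde u&=\chi\,\overline Uu, &
\partial_\theta\widetilde u&=-i\chi\,(cUu-\bar c\,\overline Uu).
\end{align*}
All four derivatives are $O(A)$ in $L^2_{\mathrm{loc}}$. Fix $\varpi\in C_c^\infty(\C^*\times\C)$ of integral one, and set
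\[
w(x)=\int\widetilde u(x,\eta,c)\varpi(\eta,c)\,d\eta\,dc .
\]
The Poincar\'e inequality in $(\eta,c)$, applied after mollification, gives
\begin{equation}\label{eq:poincare}
\widetilde u(x,\eta,c)-w(x)=O(A)\quad\text{in }L^2_{\mathrm{loc}} .
\end{equation}

\emph{Equivariance.} Left multiplication by $\gamma$ sends $(x,\eta)$ to $(\gamma x,\gamma'(x)\eta)$. Hence $\widetilde u(\gamma g)=\chi(\gamma'(x))\rho(\gamma)\widetilde u(g)$. Together with \eqref{eq:poincare}, this shows that
\[
\|w\circ\gamma-\chi(\gamma')\rho(\gamma)w\|_{L^2(O)}\leq CA,\qquad\gamma\in S .
\]

\emph{Support.} Let $x$ range over a bounded set and $(\eta,c)$ over $\supp\varpi$. The base point of $ga_{e^{-t}}$ is at bounded distance from $(x,e^{-t})$. If this frame lies over $\U$, it is at bounded distance from the convex hull of $\Lambda$, which forces $\dist(x,\Lambda)\leq Ce^{-t}$. For $x\notin\Lambda$, the integral \eqref{eq:resolvent} therefore runs over the bounded interval where $e^t\leq C/\dist(x,\Lambda)$. It is entire in $s$, so it still represents $u$ there. Consequently
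\begin{equation}\label{eq:outside}
|w(x)|\leq CA\dist(x,\Lambda)^{-2},\qquad x\notin\Lambda .
\end{equation}

\emph{Conclusion.} Fix $\psi\in C_c^\infty(D)$ equal to $1$ on $O$ and on all $\gamma O$, $\gamma\in S$. We have shown that $\A(\psi w)\leq CA$. Theorem \ref{thm:technical} gives $\|\psi w\|_{-m}\leq Ch^{-2}A$. By \eqref{eq:outside}, $(1-\psi)w$ is locally bounded by $CA$.

Every frame of $M$ has a lift in the chart \eqref{eq:coordinates}. With a partition of unity, $\langle u,f_2\rangle$ becomes a finite sum of integrals over compact subsets of this chart. In each of them substitute $u=\chi(\eta)^{-1}(w+O_{L^2}(A))$. Since $\chi(\eta)$ does not depend on $x$, the distribution $w$ is paired with a compactly supported function whose $C^m$ norm is $O(\|f_2\|_{C^m})$. This proves \eqref{eq:mainbound} away from the poles. A meromorphic function obeying this bound has no pole in \eqref{eq:region}.
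\end{proof}

The last assertion of Theorem \ref{thm:main} follows from (i) and (ii). Indeed, only finitely many spins satisfy $|\ell|<R$, and each has finitely many resonances in the compact set $1-\beta\leq\re s\leq2$, $|\im s|\leq R$.

\begin{proof}[Proof of Corollary \ref{cor:expansion}]
Take $\rho$ trivial. Choose $0<\beta'<\min(\beta,1)$ so that the line $\re s=1-\beta'$ contains no resonance. Let $s_1,\dots,s_J$ be the resonances, of all spins, to its right. Different spins are orthogonal, and the $C^k$ norms of the Fourier modes of $f_1,f_2$ decay faster than any power of $|\ell|$. On each mode we have
\[
\Rs_\ell(s)=\sum_{k=0}^3\frac{(3-X)^k}{(s+1)^{k+1}}+\frac{\Rs_\ell(s)(3-X)^4}{(s+1)^4}.
\]
By Laplace inversion, the correlation of the modes $f_{1,\ell}$ and $f_{2,\ell}$ is the sum of a term $O(\langle t\rangle^3e^{-3t})$ and of
\[
\frac1{2\pi i}\int_{\re s=3}\frac{e^{(s-2)t}}{(s+1)^4}\bigl\langle\Rs_\ell(s)(3-X)^4f_{1,\ell},f_{2,\ell}\bigr\rangle\,ds .
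\]
By \eqref{eq:mainbound} we may move the contour to $\re s=1-\beta'$. For $|\ell|\geq R$ no pole is crossed, and the new integral is $O(\ell^2e^{-(1+\beta')t})$ times fixed $C^k$ norms of the two modes. The finitely many remaining spins contribute residues and an error $O(e^{-(1+\beta')t})$. Summing over $\ell$ finishes the proof.
\end{proof}

\section{Proof of the boundary estimate}\label{sec:proof}

\subsection{Control of high frequencies}
The first estimate does not use the absence of circles.

\begin{lemma}\label{lem:high}
There are an even integer $m>0$ and $R_0,C>0$ with the following property. If $0\leq\sigma\leq2$, $h\leq1$ and $\A(w)<\infty$, then
\[
\|w\|_{-m}\leq C\|\mathbf 1_{|hD|\leq R_0}w\|_{L^2}+C\A(w).
\]
\end{lemma}

\begin{proof}
Choose $\psi_i\in C_c^\infty(O\cap\{|\gamma_i'|>2\})$ with $\sum_i\psi_i=1$ near $\Lambda$. For a test function $\varphi$, define
\[
L\varphi=\sum_{i=1}^p(b_i\varphi)\circ\gamma_i^{-1},\qquad
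b_i=|\gamma_i'|^{-2}\,\overline{\chi(\gamma_i')}^{\,-1}\psi_i\,\rho(\gamma_i).
\]
Apply the equivariance term of \eqref{eq:defect} to each $\psi_i\varphi$, and the support term to $(1-\sum\psi_i)\varphi$. After a change of variables we obtain
\begin{equation}\label{eq:transfer}
|\langle w,\varphi\rangle-\langle w,L\varphi\rangle|\leq C\A(w)\|\varphi\|_0 .
\end{equation}
Since $h|\zeta|=1$, every semiclassical derivative $(h\partial)^\alpha b_i$ is bounded uniformly in $s$, $\ell$ and $\rho$. For even $k$, the part of $(1-h^2\Delta)^{k/2}L\varphi$ containing $k$ derivatives of $\varphi$ is
\[
\sum_i\bigl(|\gamma_i'|^{-k}b_i(-h^2\Delta)^{k/2}\varphi\bigr)\circ\gamma_i^{-1}.
\]
Therefore
\[
\|L\varphi\|_k\leq C_02^{-k}\|\varphi\|_k+C_k\|\varphi\|_{k-1},
\]
with $C_0$ independent of $k$. Fix an even $m>0$ with $C_02^{-m}\leq1/4$. For even $k\geq m$ we get $\|L\varphi\|_k\leq\frac12\|\varphi\|_k$ whenever $\widehat\varphi$ is supported in $|h\xi|\geq4C_k$.

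As $w$ has compact support, $\|w\|_{-k}<\infty$ for some even $k\geq m$. For $\varepsilon>0$ put
\[
M_\varepsilon=\sup_{\varphi\neq0}\frac{|\langle w,\varphi\rangle|}{\|\varphi\|_m+\varepsilon\|\varphi\|_k}<\infty .
\]
Split $\varphi$ at the frequency $|h\xi|=R_1$, where $R_1=4\max(C_m,C_k)$, and apply \eqref{eq:transfer} to the high frequency part. This gives
\[
M_\varepsilon\leq\|\mathbf 1_{|hD|\leq R_1}w\|_{L^2}+\tfrac12M_\varepsilon+C\A(w).
\]
Letting $\varepsilon\to0$ shows that $\|w\|_{-m}<\infty$. We may now repeat the argument with $k=m$. This proves the lemma with $R_0=4C_m$.
\end{proof}

\subsection{The semiclassical formulation}
Take $m$ from Lemma \ref{lem:high}, and suppose that Theorem \ref{thm:technical} fails for this $m$. There are then $s_j,\ell_j,\rho_j$ and $w_j$ such that, after extraction,
\begin{equation}\label{eq:sequence}
\begin{gathered}
h_j\to0,\qquad\sigma_j\to\sigma\in[1,2],\qquad h_j\zeta_j\to\omega,\quad|\omega|=1,\\
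\|w_j\|_{-m}=1,\qquad\A(w_j)=o(h_j^2).
\end{gathered}
\end{equation}
The normalization is possible because Lemma \ref{lem:high} shows that $\|w_j\|_{-m}$ is finite. The same lemma gives, for large $j$,
\begin{equation}\label{eq:mass}
\|\mathbf 1_{|h_jD|\leq R_0}w_j\|_{L^2}\geq c>0 .
\end{equation}
Let $\mu$ be a semiclassical measure of $(w_j)$. For $x\in\Lambda$ define
\[
Y_x=\Bigl\{\frac{2\omega}{x-y}:y\in\Lambda\setminus\{x\}\Bigr\},\qquad
\mathcal T=\{(x,\xi):x\in\Lambda,\ \xi\in Y_x\}.
\]
Since $\Lambda$ is compact, $Y_x$ is closed in $\C$ and $\mathcal T$ is closed in $\C\times\C$.

\begin{proposition}\label{prop:support}
The measure $\mu$ is supported in $\mathcal T$.
\end{proposition}

\begin{proof}
By property (b) of \S\ref{ssec:measures}, $\mu$ is supported in $\Lambda\times\C$. We identify this set with $\mathcal P$ through
\[
\xi=\frac{2\omega}{x-y},
\]
where $\xi=0$ corresponds to $y=\infty$.

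For $\gamma\in S$, apply property (c) locally, with $a=|\gamma'|^{\sigma-2}$ and $F=\omega\log\gamma'$; see \eqref{eq:character}. Taking the logarithmic derivative in $x$ of $(\gamma x-\gamma y)^2=\gamma'(x)\gamma'(y)(x-y)^2$ gives
\[
\frac{2\gamma'(x)}{\gamma x-\gamma y}=\frac2{x-y}+\frac{\gamma''(x)}{\gamma'(x)} .
\]
So $\widetilde\gamma$ is the diagonal action of $\gamma$ on $\mathcal P$, and
\begin{equation}\label{eq:conformal}
\mu(\gamma E)=\int_E|\gamma'(x)|^{2\sigma-2}\,d\mu(x,y),\qquad E\subset\mathcal P .
\end{equation}
By the chain rule, this holds for all $\gamma\in\Gamma$.

The group $\Gamma$ acts freely and properly discontinuously on $\wC\setminus\Lambda$. This set is therefore a countable union of discs $B$, each having pairwise disjoint translates. For such a disc, put $E=\Lambda\times B$. With $\mathcal K$ as in Lemma \ref{lem:expansion},
\[
\infty>\mu(\mathcal K)\geq\sum_{\gamma\in\Gamma}\mu(\gamma E\cap\mathcal K)
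=\int_E\sum_{\gamma\in\Gamma}\mathbf 1_{\mathcal K}(\gamma x,\gamma y)|\gamma'(x)|^{2\sigma-2}\,d\mu .
\]
Since $\sigma\geq1$, Lemma \ref{lem:expansion} shows that the integrand is infinite at every point of $E$. Hence $\mu(E)=0$. So $y\in\Lambda$ almost everywhere, as claimed.
\end{proof}

\subsection{Magnification at the scale $h$}

\begin{proposition}\label{prop:blowup}
There are $x\in\Lambda$ and a nonzero scalar distribution $W\in\mathcal S'(\C)$ such that $\supp W\neq\C$ and $\supp\widehat W\subset Y_x$.
\end{proposition}

\begin{proof}
Put $v_j=(1-h_j^2\Delta)^{-m/2}w_j$, so that $\|v_j\|_{L^2}=1$. For $\varphi\in\mathcal S(\C)$, write
\[
v_j[\varphi](x)=\int v_j(x+h_jz)\varphi(z)\,dz=\check\varphi(h_jD)v_j(x),\qquad
\check\varphi(\xi)=\int\varphi(z)e^{i\re(\xi z)}\,dz .
\]

\emph{Choice of the centres.} Let $\varphi_0(z)=e^{-|z|^2}$. Since $\check\varphi_0>0$, \eqref{eq:mass} gives $\|v_j[\varphi_0]\|_{L^2}^2\geq c_0>0$ for large $j$. We measure the local size of $v_j$ by
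\[
T_j(x)=\int|v_j(x+h_jz)|^2\langle z\rangle^{-4}\,dz,\qquad\int T_j(x)\,dx=\pi .
\]
Consider all pairs of open discs $B,B'$, with rational centres and radii, such that $\overline B\times\overline{B'}$ does not meet $\mathcal T$. For each pair choose a smooth function $f$ which is positive on $B$ and zero outside $B$. Choose also countably many $\varphi$ such that the $\check\varphi$ form a dense subset of $C_c^\infty(B')$. List all the resulting pairs as $(f_k,\varphi_k)_{k\geq1}$.

By Proposition \ref{prop:support} and property (a), $\|f_kv_j[\varphi_k]\|_{L^2}\to0$ for each $k$. So if $k_j\to\infty$ slowly enough, the function
\[
E_j=k_j\sum_{k=1}^{k_j}|f_kv_j[\varphi_k]|^2
\]
has integral tending to $0$. Put $c_1=c_0/(4\pi)$. For large $j$, the function
\[
|v_j[\varphi_0](x)|^2-c_1T_j(x)-c_1\langle x\rangle^{-4}-E_j(x)
\]
has positive integral. Hence there is $x_j\in\C$ such that $N_j=|v_j[\varphi_0](x_j)|$ satisfies
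\begin{equation}\label{eq:centre}
N_j^2\geq c_1T_j(x_j)+c_1\langle x_j\rangle^{-4}+E_j(x_j).
\end{equation}

\emph{Passage to the limit.} Let $e_j=v_j[\varphi_0](x_j)/N_j$, a unit vector. Define the scalar function
\[
V_j(z)=N_j^{-1}\langle v_j(x_j+h_jz),e_j\rangle .
\]
By \eqref{eq:centre}, for $1\leq k\leq k_j$,
\begin{equation}\label{eq:three}
\int V_j\varphi_0=1,\qquad\int|V_j|^2\langle z\rangle^{-4}\leq c_1^{-1},\qquad
|f_k(x_j)|\Bigl|\int V_j\varphi_k\Bigr|\leq k_j^{-1/2}.
\end{equation}
After extraction, $V_j$ converges weakly in $L^2(\langle z\rangle^{-4}dz)$ to some $V\neq0$. Put $W=(1-\Delta)^{m/2}V$. Then $W\neq0$, $\supp\widehat W=\supp\widehat V$, and $W$ is the limit in $\mathcal S'$ of
\[
W_j(z)=N_j^{-1}\langle w_j(x_j+h_jz),e_j\rangle .
\]
If $x_j\to\infty$ along a subsequence, then $W_j$ eventually vanishes on every compact set, which is impossible. So we may assume that $x_j\to x\in\C$. By \eqref{eq:centre}, $N_j$ is then bounded below.

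\emph{The support of $W$.} Put $\Lambda_j=(\Lambda-x_j)/h_j$. By Lemma \ref{lem:tangent} we may assume that $\Lambda_j\to\Lambda_\infty$, where $\Lambda_\infty$ is empty or of the form $k\Lambda\cap\C$. In both cases $\Lambda_\infty\neq\C$. By \eqref{eq:defect} and \eqref{eq:sequence},
\[
|W_j(z)|\leq\frac{\A(w_j)}{N_jh_j^2\dist(z,\Lambda_j)^2}\longrightarrow0
\]
locally uniformly on $\C\setminus\Lambda_\infty$. Thus $\supp W\subset\Lambda_\infty$. In particular $\Lambda_\infty$ is not empty, so $x\in\Lambda$.

\emph{The support of $\widehat W$.} Let $\xi\notin Y_x$. One of our pairs of discs has $x\in B$ and $\xi\in B'$. For the corresponding indices $k$ we have $f_k(x_j)\to f_k(x)>0$. The last bound in \eqref{eq:three} then gives $\int V\varphi_k=0$. By density, $\widehat V$ vanishes on $B'$.
\end{proof}

\textbf{Deriving the contradiction.} Apply Lemma \ref{lem:uncertainty} to the distribution $W$ of Proposition \ref{prop:blowup}. Our pairing $\re(\xi z)$ differs from the Euclidean one by a reflection of $\xi$, which does not affect the conclusion. We obtain $\nu\in\C$, with $|\nu|=1$, such that
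\[
\dist(\lambda\nu,Y_x)=o(|\lambda|),\qquad\lambda\to\pm\infty .
\]
Fix $\tau\in\R\setminus\{0\}$ and take $\lambda=n/\tau$. There are $y_n\in\Lambda$ with
\[
\frac{2\omega}{x-y_n}=\frac{n\nu}\tau(1+o(1)),\qquad\text{that is,}\qquad n(y_n-x)\longrightarrow-\frac{2\omega}\nu\,\tau .
\]
Every subsequential limit of the sets $n(\Lambda-x)$ therefore contains the line $\R\,\omega/\nu$. By Lemma \ref{lem:tangent}, a M\"obius image of $\Lambda$ contains this line. Since $\Lambda$ is closed, it contains a round circle. This contradicts the hypothesis and proves Theorem \ref{thm:technical}.\qed

\section{Resonances on the critical line}

We now prove Theorem \ref{thm:main}(ii). The construction is a Poincar\'e series attached to a geodesic cycle, in the spirit of \cite{KuM82}.

Let $P\subset\Hh^3$ be a plane covering a closed totally geodesic surface. Its boundary circle $C_0$ lies in $\Lambda$. Let $\mathcal C=\Gamma C_0$, and write $r(C)$ for the radius of $C\in\mathcal C$.

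\begin{lemma}\label{lem:radii}
We have $\sum_{C\in\mathcal C}r(C)^2<\infty$.
\end{lemma}

\begin{proof}
The stabilizer of $P$ acts cocompactly on $P$. So the family $\Gamma P$ is locally finite, and its union lies within a bounded distance $d_0$ of $\Gamma o$. The highest point of the plane spanned by $C$ is at distance $\log(1/r(C))+O(1)$ from $o$. Assign to $C$ a point of $\Gamma o$ within distance $d_0$ of that point. By local finiteness, each orbit point is used a bounded number of times. The sum is thus bounded by a multiple of $\sum_\gamma e^{-2d(o,\gamma o)}$, which converges because $\delta<2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(ii)}]
Let $\ell\neq0$ be even. For a circle or line $C$ with unit tangent vector $\mathbf t\in\C$, and a test function $\varphi$, put
\[
I_C(\varphi)=\int_C\varphi(x)\,\mathbf t(x)^\ell\,|dx| .
\]
Since $\ell$ is even, this does not depend on the orientation. For $k\in G$, a change of variables gives
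\begin{equation}\label{eq:covariance}
I_{kC}(\varphi)=I_C(k^\sharp\varphi),\qquad k^\sharp\varphi=|k'|\Bigl(\frac{k'}{|k'|}\Bigr)^\ell\varphi\circ k .
\end{equation}
If $C$ is a circle of radius $r$, two integrations by parts in the angle give
\begin{equation}\label{eq:parts}
|I_C(\varphi)|\leq\mathrm{const}\cdot\ell^{-2}(r^2+r^3)\|\varphi\|_{C^2}.
\end{equation}
By Lemma \ref{lem:radii}, the series $w_\ell=\sum_{C\in\mathcal C}I_C$ defines a distribution supported in $\Lambda$. By \eqref{eq:covariance}, $w_\ell(\varphi)=w_\ell(\gamma^\sharp\varphi)$ for all $\gamma\in\Gamma$. Equivalently,
\[
w_\ell\circ\gamma=\chi(\gamma')w_\ell,
\]
where $\chi$ is the character \eqref{eq:character} with $s=1$.

We check that $w_\ell\neq0$ when $|\ell|$ is large. The other circles of $\mathcal C$ meet $C_0$ in a countable set. So we can choose $k\in G$ with $k(\R\cup\{\infty\})=C_0$, such that $k(\infty)$ lies on no other circle of $\mathcal C$. Fix $\psi\in C_c^\infty(\C\setminus\{k^{-1}\infty\})$ with $\int_\R\psi=1$. Define $\varphi_\ell\in C_c^\infty(\C)$ by $k^\sharp\varphi_\ell=\psi$. Then
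\[
w_\ell(\varphi_\ell)=1+\sum_{C\in\mathcal C\setminus\{C_0\}}I_{k^{-1}C}(\psi).
\]
Each $k^{-1}C$ in the sum is a circle of finite radius. The map $k$ is bi-Lipschitz for the spherical metric. By Lemma \ref{lem:radii}, among the circles $k^{-1}C$ meeting $\supp\psi$, only finitely many have radius at least $1$, and the others have square-summable radii. Since $\psi$ does not depend on $\ell$, \eqref{eq:parts} gives $w_\ell(\varphi_\ell)=1+O(\ell^{-2})$.

Finally, in the coordinates \eqref{eq:coordinates}, define
\[
u(g)=\chi(\eta)^{-1}w_\ell(x),
\]
and extend $u$ by zero across $\{g(0)=\infty\}$. This distribution is nonzero, is $\Gamma$-invariant and has spin $\ell$. It satisfies $(X-1)u=0$ and is supported in $\{g(0)\in\Lambda\}$. It is a smooth function times a distribution of $g(0)$, so $\mathrm{WF}(u)\subset E_u^*$. By \eqref{eq:state}, $s=1$ is a resonance of spin $\ell$.
\end{proof}

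\begin{thebibliography}{MMO17}

\bibitem[BD18]{BD18} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018), 825--867.

\bibitem[Coh25]{Coh25} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. 202 (2025).

\bibitem[Dya16]{Dya16} S. Dyatlov, \emph{Spectral gaps for normally hyperbolic trapping}, Ann. Inst. Fourier 66 (2016), 55--82.

\bibitem[DFG15]{DFG15} S. Dyatlov, F. Faure and C. Guillarmou, \emph{Power spectrum of the geodesic flow on hyperbolic manifolds}, Anal. PDE 8 (2015), 923--1000.

\bibitem[DG16]{DG16} S. Dyatlov and C. Guillarmou, \emph{Pollicott--Ruelle resonances for open systems}, Ann. Henri Poincar\'e 17 (2016), 3089--3146.

\bibitem[DZa16]{DZa16} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016), 1011--1094.

\bibitem[DZ19]{DZ19} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, Grad. Stud. Math. 200, AMS, 2019.

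\bibitem[DZ20]{DZ20} S. Dyatlov and M. Zworski, \emph{Fractal uncertainty for transfer operators}, Int. Math. Res. Not. (2020), 781--812.

\bibitem[GHW18]{GHW18} C. Guillarmou, J. Hilgert and T. Weich, \emph{Classical and quantum resonances for hyperbolic surfaces}, Math. Ann. 370 (2018), 1231--1275.

\bibitem[GK21]{GK21} C. Guillarmou and B. K\"uster, \emph{Spectral theory of the frame flow on hyperbolic 3-manifolds}, with an appendix by C. Hadfield, Ann. Henri Poincar\'e 22 (2021), 3565--3617.

\bibitem[H\"or90]{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem[KM25]{KM25} E. Kim and N. Miller, \emph{Semiclassical measures on hyperbolic manifolds}, preprint, 2025.

\bibitem[KuM82]{KuM82} S. Kudla and J. Millson, \emph{Geodesic cycles and the Weil representation I}, Compositio Math. 45 (1982), 207--271.

\bibitem[MMO17]{MMO17} C. McMullen, A. Mohammadi and H. Oh, \emph{Geodesic planes in hyperbolic 3-manifolds}, Invent. Math. 209 (2017), 425--461.

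\bibitem[MO15]{MO15} A. Mohammadi and H. Oh, \emph{Matrix coefficients, counting and primes for orbits of geometrically finite groups}, J. Eur. Math. Soc. 17 (2015), 837--897.

\bibitem[Nam26]{Nam26} J. Namazi, \emph{Spectral theory of frame flows on closed hyperbolic manifolds}, preprint, 2026.

\bibitem[Rat91]{Rat91} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991), 545--607.

\bibitem[SW21]{SW21} P. Sarkar and D. Winter, \emph{Exponential mixing of frame flows for convex cocompact hyperbolic manifolds}, Compos. Math. 157 (2021), 2585--2634.

\bibitem[Sj\"o82]{Sjo82} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).

\bibitem[Sul84]{Sul84} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984), 259--277.

\bibitem[Zwo17]{Zwo17} M. Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math. Sci. 7 (2017), 1--85.

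\end{thebibliography}

\end{document}
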